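\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Xhat}{\widehat{\mathcal X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\BS}{$\mathrm{[BS]}$}
\newcommand{\MC}{$\mathrm{[M]}$}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Index estimates for motions under singular potentials]{Index estimates for motions under singular potentials\\ and the finiteness of the action spectrum}
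\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $n$-body problem with a potential homogeneous of degree $-\alpha\in(-2,0)$, for arbitrary masses and in any dimension. We prove that the Morse index of an arbitrary solution bounds the integral of the potential, and that it bounds linearly the total angle through which the bodies turn around one another. It follows that every solution of finite index is an asymptotic motion; in particular, non-collision singularities have infinite index. In the plane, the index bounds the length of the braid of a periodic solution. Hence Poincar\'e's minimisation in a free homotopy class gives a collision-free orbit in only finitely many classes. We also prove that the infimum of the action takes only finitely many values as the class varies, which extends Gordon's theorem from two bodies to any number of bodies.
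\end{abstract}
\maketitle

\section{Introduction}

A solution of the $n$-body problem found by minimisation or by a minimax argument comes with an upper bound on its Morse index, and often with little other information. This paper determines what such a bound implies about the motion. Given masses $m_1,\dots,m_n>0$ and an exponent $\alpha\in(0,2)$, let
\[
U(q)=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|^{\alpha}} .
\]
The gravitational case is $\alpha=1$. We write $\X$ for the space of configurations in $\R^d$, $d\ge2$, with barycentre at the origin, and $\Xhat$ for the set of collision-free ones. Norms and gradients on $\X$ refer to the mass scalar product. Newton's equations $\ddot q=\nabla U(q)$ are the Euler--Lagrange equations of the action $\A(q)=\int\frac12|\dot q|^2+U(q)\,dt$. By a \emph{solution} we always mean a collision-free one. Its \emph{Morse index} $\iota(q;J)$ on an interval $J$ is the supremum of the dimensions of the spaces of variations, compactly supported in the interior of $J$, on which
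\[
\Q(\xi)=\int_J|\dot\xi|^2+D^2U(q)[\xi,\xi]\,dt
\]
is negative definite. It counts conjugate points.

For a set $K$ of bodies, let $x_K$ be their configuration relative to their own barycentre. Put $\beta=\frac2{2+\alpha}$ and $\gamma=\frac{2-\alpha}{2+\alpha}$.

\begin{defn}\label{def:as}
A solution with maximal forward interval $[0,T)$ is an \emph{asymptotic motion} in the following two cases.
\begin{enumerate}
\item[(i)] $T<+\infty$, the limit $a=\lim_{t\to T}q(t)$ exists, and $x_K(t)/(T-t)^\beta$ converges to a central configuration for every maximal set $K$ of two or more bodies with equal $a_i$.
\item[(ii)] $T=+\infty$, the limit $a=\lim_{t\to\infty}q(t)/t$ exists, and $x_K(t)/t^\beta$ converges to a central configuration for every such $K$.
\end{enumerate}
We call these sets $K$ the \emph{final clusters}, and the limits $s_K$ of $x_K/|x_K|$ their \emph{limit shapes}.
\end{defn}

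The index of asymptotic motions is well understood. Barutello and Secchi \cite{BS08} and Barutello, Hu, Portaluri and Terracini \cite{BHPT} treated total collisions, and the latter paper also treats completely parabolic motions. They showed that finiteness of the index is governed by the \BS-condition
\begin{equation}\label{eq:BS}
\text{the least eigenvalue of }D^2(U_K|_{\E_K})(s_K)\ >\ -\frac{(2-\alpha)^2}{8}\,U_K(s_K),
\end{equation}
where $U_K$ is the potential of the cluster and $\E_K$ is its inertia ellipsoid. The theory was extended to hyperbolic and doubly asymptotic motions by Hu, Ou and Yu \cite{HOY21}, and to partial collisions by Hu, Portaluri and Wu \cite{HPW26}. In a related direction, Tanaka \cite{Tan93} and Yu \cite{Yu19} used the index to bound the number of binary collisions of a generalised solution.

The theory of \cite{BHPT} was proposed as the first step towards a Morse theory for singular systems. It starts from the behaviour of a motion and computes its index. A Morse theory also needs estimates in the opposite direction, valid for solutions about which nothing else is known. We prove two such estimates (Theorems \ref{thm:action} and \ref{thm:rotation}). For every solution and every interval $J$,
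\begin{align}
\int_JU(q)\,dt&\le C\,\bigl(1+\iota(q;J)\bigr)^{1-\gamma}\,|J|^\gamma, \label{eq:I1}\\
\Theta(q;J):=\sum_{i<j}\int_J\Bigl|\frac{d}{dt}\,\frac{q_i-q_j}{|q_i-q_j|}\Bigr|\,dt&\le C\,\bigl(1+\iota(q;J)\bigr). \label{eq:I2}
\end{align}
The constant depends only on the masses, $\alpha$ and $d$. There is no assumption on the energy, on the size of the system, or on how close the bodies come to one another. Iterating a relative equilibrium shows that the powers of the index are optimal.

The first consequence is Theorem \ref{thm:class}: \emph{every solution of finite Morse index is an asymptotic motion.} Thus non-collision singularities, such as those of Xia \cite{Xia92}, have infinitely many conjugate points. So do superhyperbolic, oscillatory and bounded motions. A classification of this kind was known for free time minimisers \cite{DM14,BM22}, where one can compare the motion with distant paths, as in Maderna's H\"older estimate \cite{Mad12}. An index bound allows no such comparison.

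The second consequence concerns a problem that goes back to Poincar\'e \cite{Poi96}. Let $d=2$ and let $\sigma$ be a free homotopy class of loops in $\Xhat$, that is, a conjugacy class of pure braids. Let $A(\sigma)$ be the infimum of the action over the loops of period one in $\sigma$. For which $\sigma$ is it attained by a solution? For $\alpha\ge2$ it is attained in every tied class \cite{Mon98}. For $\alpha=1$ and two bodies, Gordon \cite{Gor77} found that it is attained only for winding number $\pm1$, and that $A$ has the same value on all non-trivial classes. Venturelli \cite{Ven01} proved an analogue for the homology classes of three bodies in which all three winding numbers are non-zero. Montgomery \cite{Mon02} studied the numbers $A(\sigma)$, the \emph{action spectrum}, for three bodies, and expected minimisers to collide in almost every class; see also the account in \cite{MM15}. Theorem \ref{thm:spectrum} confirms this for all $n$, all masses and all $\alpha<2$:
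\begin{itemize}
\item only finitely many classes contain a periodic solution whose index is below a given bound, so only finitely many contain a collision-free local minimiser;
\item the action spectrum is a finite set;
\item in all sufficiently entangled classes, the minimisers are the homothetic ejection--collision motions of the minimal central configurations.
\end{itemize}

The model for these results lies outside Celestial Mechanics. The index bounds the solutions of superlinear elliptic equations \cite{BL92}, and it controls the total curvature and the topology of minimal surfaces \cite{FC85,CKM17}. As in those theories, we prove \eqref{eq:I1} by a blow-up argument. The negative directions come from Kepler's third law: a bound cluster lowers its action if its size and its clock are slowly modulated together. The use of separate variations for each cluster is taken from \cite{FT04,BFT08}. Estimate \eqref{eq:I2} follows from \eqref{eq:I1} by an induction over clusters, in which long passages near the collision manifold are controlled by the \L ojasiewicz inequality, in the manner of \cite{HJ98,CJ03}. That a single collision or parabolic solution has no infinite spin was proved by Wang and Yu \cite{WY26}, after Moeckel and Montgomery \cite{MM25}. Here we need a bound that is uniform over all solutions of given index.

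We do not obtain explicit constants, so we cannot list the exceptional homotopy classes. We also do not decide the case of equality in \eqref{eq:BS}.

The following symbols are used throughout.
\begin{itemize}
\item $\beta=\frac2{2+\alpha}$ and $\gamma=2\beta-1=1-\alpha\beta\in(0,1)$.
\item $x,r,s,h$ are the configuration, size, shape and energy of a cluster, and $F$ is the tidal force on it.
\item $\tau,v,H,f$ are the corresponding McGehee quantities.
\item $c,C$ are positive constants depending only on the masses, $\alpha$ and $d$, unless otherwise stated.
\end{itemize}

\tableofcontents

\section{Variational setting and cluster equations}\label{sec:setting}

In Subsection \ref{sub:stable} we reduce the index estimates to arcs without conjugate points. Subsection \ref{sub:clusters} introduces a class of paths that contains both the solutions and the minimisers in a homotopy class. In Subsection \ref{sub:McG} we write the equations of a cluster in McGehee coordinates.

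\subsection{Stable arcs}\label{sub:stable}

A solution is \emph{stable} on $J$ if $\iota(q;J)=0$. The rescaling $q(t)\mapsto\rho^{-\beta}q(\rho t)$ maps solutions to solutions. It preserves $\iota$, $\Theta$ and the ratio $|J|^{-\gamma}\int_JU$, and it multiplies energies by $\rho^{1-\gamma}$.

\begin{lem}\label{lem:cut}
If $q$ is a solution on a compact interval $J$, then $J$ can be divided into at most $2\iota(q;J)+1$ intervals on which $q$ is stable.
\end{lem}

\begin{proof}
By Poincar\'e's inequality, $q$ is stable on all sufficiently short subintervals. Starting from the left, divide $J$ into finitely many successive maximal stable intervals. The union of two consecutive ones carries a negative variation, and variations with disjoint supports are $\Q$-orthogonal.
\end{proof}

\subsection{Clusters, stationary paths and minimisers}\label{sub:clusters}

A \emph{cluster} is a non-empty set $K$ of bodies. Let $c_K$ be its barycentre and $U_K$ the sum of the terms of $U$ with $i,j\in K$. Omitting $K$ when it is clear, we put
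\[
x=x_K=(q_i-c_K)_{i\in K},\qquad r=|x|,\qquad s=x/r\in\E_K,\qquad h=\tfrac12|\dot x|^2-U_K(x).
\]
Here $\E_K$ is the whole unit sphere, collisions included. Along a solution, $\ddot x=\nabla U_K(x)+F$. The component $F_i$ is the acceleration of the body $i\in K$ due to the bodies outside $K$, minus the mass-weighted mean of these accelerations.

Suppose that $|q_l-q_i|\ge D_l$ for all $i\in K$ and $l\notin K$. On $\{|y|\ge D\}$ the map $y/|y|^{\alpha+2}$ and its differential have Lipschitz constants $CD^{-\alpha-2}$ and $CD^{-\alpha-3}$. Hence
\begin{equation}\label{eq:tidal}
|F|\le Cr\sum_{l\notin K}D_l^{-\alpha-2},\qquad
|\dot F|\le C\sum_{l\notin K}D_l^{-\alpha-2}\Bigl(|\dot x|+\frac r{D_l}\max_{i\in K}|\dot q_l-\dot q_i|\Bigr).
\end{equation}

\begin{defn}
An $H^1$ path of finite action is \emph{stationary} if the following holds for every cluster $K$. On each interval on which no body of $K$ meets a body outside $K$, the barycentre $c_K$ obeys Newton's law under the external forces and, in the sense of distributions,
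\begin{equation}\label{eq:virial}
\frac{d^2}{dt^2}r^2=4h+(4-2\alpha)U_K(x)+2\ip xF,\qquad \dot h=\ip{\dot x}F .
\end{equation}
\end{defn}

On such an interval $h$ is absolutely continuous and $r^2$ is of class $C^1$. Solutions are stationary. Conversely, taking for $K$ a single body, we see that each body of a stationary path obeys Newton's equation as long as it does not collide.

Let $a,g$ be real functions and $b$ an $\R^d$-valued function, all smooth and compactly supported in an interval $J$. We deform one cluster by
\begin{equation}\label{eq:deform}
x_K^\vartheta(t)=\bigl(1+\vartheta a(t)\bigr)\,x_K\bigl(t+\vartheta g(t)\bigr),\qquad c_K^\vartheta=c_K+\vartheta b,
\end{equation}
and leave the other bodies unchanged. (Moving the total barycentre back to the origin afterwards can only lower the action.) The deformation is \emph{admissible} up to $\vartheta_0$ if, for $0\le\vartheta\le\vartheta_0$, we have $1+\vartheta a>0$ and $1+\vartheta\dot g>0$, and no body of $K$ meets a body outside $K$ on $J$. A path of finite action is \emph{weakly minimal} if no admissible deformation lowers its action.

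A weakly minimal path is stationary. Indeed, the derivative of the action at $\vartheta=0$ vanishes. The term in $b$ gives Newton's law for $c_K$, and the terms in $a$ and $g$ are
\[
\int\dot a\ip x{\dot x}+a\bigl(|\dot x|^2-\alpha U_K+\ip xF\bigr)\,dt,\qquad \int\dot g\,h+g\ip{\dot x}F\,dt,
\]
which give \eqref{eq:virial}.

We regard a free homotopy class $\sigma$ as a set of collision-free $H^1$ loops of period one, and write $\overline\sigma$ for the set of $H^1$ loops that are uniform limits of loops in $\sigma$. A \emph{minimiser of $\sigma$} is a loop of least action in $\overline\sigma$. An admissible deformation of a loop in $\overline\sigma$, applied to a nearby loop of $\sigma$, is a collision-free homotopy. It therefore preserves $\overline\sigma$, and minimisers are weakly minimal.

\subsection{McGehee coordinates for a cluster}\label{sub:McG}

Let $K$ have at least two bodies. Following \cite{McG74}, where $r>0$ we set
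\[
d\tau=r^{-1/\beta}dt,\qquad v=r'/r,\qquad H=r^\alpha h,\qquad f=r^{\alpha+1}F,
\]
with $'=d/d\tau$. Thus $\frac d{dt}r^{1/\beta}=v/\beta$. The definition of $h$ and \eqref{eq:virial} become
\begin{gather}
v^2+|s'|^2=2U_K(s)+2H,\label{eq:energy}\\
v'=\bigl(1-\tfrac\alpha2\bigr)|s'|^2+\alpha H+\ip sf,\qquad h'=r^{-\alpha}\ip{vs+s'}f .\label{eq:v}
\end{gather}
Let $W=U_K|_{\E_K}$. Where there is no collision inside $K$, we also have
\begin{equation}\label{eq:s}
s''+|s'|^2s+\bigl(1-\tfrac\alpha2\bigr)v\,s'=\nabla W(s)+f-\ip fs s .
\end{equation}
Fix $u_*>0$ with $U_K\ge u_*$ on every $\E_K$, and put $\eta=(2-\alpha)u_*/8$. From \eqref{eq:virial} and the identity $v'=(\frac\alpha2-1)v^2+\frac12r^\alpha\frac{d^2}{dt^2}r^2$ we obtain
\begin{equation}\label{eq:convex}
H\ge-\eta,\ |f|\le\eta\quad\Longrightarrow\quad
\frac{d^2}{dt^2}r^2\ge4\max(h,0)+(2-\alpha)U_K(x),\quad v'\ge\bigl(1-\tfrac\alpha2\bigr)(u_*-v^2).
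\end{equation}

The next lemma is a version of Sperling's estimate \cite{Spe70,BFT08}. We include the proof because our class of paths is different.

\begin{lem}\label{lem:sperling}
If a stationary path has a collision at an interior time $t_0$, then $U(q(t))=O(|t-t_0|^{\gamma-1})$ as $t\to t_0$.
\end{lem}

\begin{proof}
Let $K$ be a maximal cluster colliding at $t_0$. By time reversal it suffices to consider $t>t_0$. Both $H$ and $f$ are $O(r^\alpha)$, so \eqref{eq:convex} applies near $t_0$. Thus $r^2$ is strictly convex, and it vanishes at $t_0$ together with its derivative. Multiplying $\frac{d^2}{dt^2}r^2\ge cr^{-\alpha}$ by $\frac d{dt}r^2$ and integrating gives $v\ge c$. Hence $r\ge c(t-t_0)^\beta$, and $H$ and $f$ are integrable with respect to $\tau$.

Now \eqref{eq:v} shows that $v$ is bounded and that $\int|s'|^2d\tau<\infty$. In particular $\tau\to-\infty$ as $t\to t_0$. On $\tau$-intervals of length one, $W(s)$ has bounded mean by \eqref{eq:energy}, and the oscillation of $s$ tends to zero. So $W(s)$ is bounded near $t_0$, and $U_K(x)=O((t-t_0)^{-\alpha\beta})$.
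\end{proof}

\section{The Morse index and the action}\label{sec:action}

This section proves \eqref{eq:I1}. We state the theorem, set up a blow-up sequence, and rule it out in two lemmas.

\begin{thm}\label{thm:action}
There is a constant $\Lambda$, depending only on the masses, $\alpha$ and $d$, such that
\begin{equation}\label{eq:M}
\int_JU(q)\,dt\le\Lambda|J|^\gamma
\end{equation}
whenever $q$ is a solution that is stable on $J$, or $q$ is a minimiser of a free homotopy class and $|J|\le1$. Consequently every solution satisfies
\[
\int_JU(q)\,dt\le\Lambda\bigl(2\iota(q;J)+1\bigr)^{1-\gamma}|J|^\gamma .
\]
\end{thm}

The second statement follows from the first by Lemma \ref{lem:cut} and H\"older's inequality. Since $U\ge-h$ along a solution of energy $h$, it gives a uniform bound of Myers type on the distance between conjugate points.

\begin{cor}
A solution of energy $h<0$ satisfies $2\iota(q;J)+1\ge(|h|/\Lambda)^{\frac1\alpha+\frac12}\,|J|$ on every interval $J$.
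\end{cor}

\subsection{The blow-up sequence}

Suppose that \eqref{eq:M} holds for no $\Lambda$. For each path under consideration, the supremum of $|J|^{-\gamma}\int_JU$ over the subintervals of a compact interval is finite. For minimisers this follows from Lemma \ref{lem:sperling}. Choose a subinterval on which the ratio is at least half of this supremum, and rescale it to $[0,1]$. We obtain paths $q^k$ on $[0,1]$, either all stable solutions or all weakly minimal, such that
\begin{equation}\label{eq:blowup}
M_k:=\int_0^1U(q^k)\,dt\to\infty,\qquad \int_JU(q^k)\,dt\le2M_k|J|^\gamma\quad\text{for all }J\subset[0,1].
\end{equation}
Passing to a subsequence, the measures $M_k^{-1}U_K(q^k)\,dt$ converge weakly to a measure $\mu_K$ for every cluster $K$. By \eqref{eq:blowup}, these measures have no atoms, and the measure of the whole system has mass one.

From now on we omit the index $k$ on the paths. Given a cluster $K$ and a compact interval $J\subset[0,1]$, put
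\[
R_k=\bigl(M_k+\|x_K\|^2_{H^1(J)}\bigr)^{1/2}\to\infty .
\]
We say that $K$ is \emph{detached} on $J$ if, along a subsequence, there are numbers $D_l=D_{l,k}$ such that for all $i\in K$ and $l\notin K$
\begin{equation}\label{eq:detached}
|q_l-q_i|\ge D_l\ \text{ on }J,\qquad R_k+\|\dot q_l-\dot q_i\|_{L^2(J)}=O(D_l).
\end{equation}
In that case $D_l\to\infty$, and \eqref{eq:tidal} gives
\begin{equation}\label{eq:Fsmall}
\|F\|_{H^1(J)}=o(R_k).
\end{equation}

\subsection{Bound clusters are unstable}

\begin{lem}\label{lem:bound}
Let $K$ be detached on $J$. There is no open interval $Z\subset J$ on which $x/R_k\to0$ uniformly and, weakly as measures,
\[
R_k^{-2}\,U_K(x)\,dt\rightharpoonup u\,dt,\qquad R_k^{-2}|\dot x|^2dt\rightharpoonup\alpha u\,dt
\]
for a constant $u>0$.
\end{lem}

\begin{proof}
Suppose that there is one. Fix $g\in C_c^\infty(Z)$, $g\ne0$, and let $a=-\beta\dot g$. Since $(\alpha+2)\beta=2$,
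\begin{equation}\label{eq:kepler}
(a+\dot g)^2+(\alpha+1)a^2+2a\dot g=\bigl(1-4\beta+(\alpha+2)\beta^2\bigr)\dot g^2=-\gamma\dot g^2 .
\end{equation}

\emph{Stable solutions.} We vary the bodies of $K$ by $\xi=ax+g\dot x$ and keep the others fixed. Then $\dot\xi=P+g\ddot x$, where $P=\dot ax+(a+\dot g)\dot x$. Write $G=\nabla U_K(x)$. Homogeneity gives $\ip Gx=-\alpha U_K$ and $D^2U_K\,x=-(\alpha+1)G$. Therefore
\begin{align*}
|\dot\xi|^2&=|P|^2-2\alpha\dot ag\,U_K+2g(a+\dot g)\dot U_K+g^2\ip{G}{\ddot x}+\ip F{2gP+g^2\ddot x},\\
D^2U_K[\xi,\xi]&=\alpha(\alpha+1)a^2U_K-2(\alpha+1)ag\,\dot U_K+g^2\ip{\dot G}{\dot x}.
\end{align*}
We add these, use $\ip G{\ddot x}+\ip{\dot G}{\dot x}=\ddot U_K$, and integrate by parts:
\[
\int|\dot\xi|^2+D^2U_K[\xi,\xi]
=\int|P|^2+\alpha\bigl((\alpha+1)a^2+2a\dot g\bigr)U_K+2g\ip F{\dot ax+a\dot x}-g^2\ip{\dot F}{\dot x}.
\]
The terms containing $F$ or $\dot F$ are $o(R_k^2)$ by \eqref{eq:Fsmall}. So is the contribution of $D^2(U-U_K)$ to $\Q(\xi)$, which is at most $C\sum_lD_l^{-\alpha-2}\int|\xi|^2$. By the hypotheses and \eqref{eq:kepler},
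\[
R_k^{-2}\Q(\xi)\to-\alpha\gamma u\int\dot g^2<0 .
\]
This contradicts stability.

\emph{Weakly minimal paths.} We use \eqref{eq:deform} with $b=0$ and a fixed small $\vartheta$. It is admissible for large $k$, because $|x|=o(D_l)$ on $Z$. The interaction with the other bodies tends to zero. So the change of the action, divided by $R_k^2$, tends to
\[
u\int\frac\alpha2\Bigl((1+\vartheta a)^2(1+\vartheta\dot g)^2-1\Bigr)+(1+\vartheta a)^{-\alpha}-1\ dt
=-\frac{\alpha\gamma u}2\,\vartheta^2\int\dot g^2+O(\vartheta^3).
\]
This is negative, a contradiction.
\end{proof}

\subsection{Induction over clusters}

\begin{lem}\label{lem:induction}
If $K$ is detached on $J$, then $\mu_K(J)=0$.
\end{lem}

\begin{proof}
We use induction on the number of bodies in $K$; for one body there is nothing to prove. Passing to a further subsequence does not change the measures. So we may assume that $x/R_k$ converges uniformly, and weakly in $H^1(J)$, to a path $y$, and that $M_k/R_k^2\to\kappa\in[0,1]$. The mean of $h/R_k^2$ on $J$ is bounded, and its oscillation tends to zero by \eqref{eq:virial} and \eqref{eq:Fsmall}. So we may also assume that $h/R_k^2$ converges uniformly to a constant $e$. In the limit, \eqref{eq:virial} becomes
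\begin{equation}\label{eq:limitvirial}
\frac{d^2}{dt^2}|y|^2=4e+(4-2\alpha)\kappa\,\mu_K .
\end{equation}

Let $Z=\{t\in J:y(t)=0\}$ and take $t_0\in J\setminus Z$. The relation $y_i(t_0)=y_j(t_0)$ divides $K$ into proper subclusters. On a small interval around $t_0$ their mutual distances are at least $\delta R_k$ for some $\delta>0$, so their mutual potential tends to zero. Each subcluster is detached there: take $D_l=\delta R_k$ for the other bodies of $K$, and keep the old $D_l$ for $l\notin K$. By induction, $\mu_K(J\setminus Z)=0$.

Next, $Z$ is connected. Otherwise there are $t_1<t_2$ in $Z$ with $y\neq0$ between them. By \eqref{eq:limitvirial}, $|y|^2$ is then a positive multiple of $(t-t_1)(t_2-t)$ on $[t_1,t_2]$. This is impossible, because $y\in H^1$ and $y(t_1)=0$ imply $|y(t)|^2=o(t-t_1)$.

If $Z$ has at most one point we are done, since $\mu_K$ has no atoms. Otherwise \eqref{eq:limitvirial} shows that $\kappa\mu_K=u\,dt$ in the interior of $Z$, where $u=-2e/(2-\alpha)\ge0$. There $R_k^{-2}|\dot x|^2=2R_k^{-2}(h+U_K)$ converges weakly to $2e+2u=\alpha u$. Lemma \ref{lem:bound} gives $u=e=0$. If $\kappa>0$, it follows that $\mu_K(Z)=0$.

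Finally, $\kappa=0$ cannot occur in this case. Indeed, $|y|^2$ would be affine by \eqref{eq:limitvirial}, and hence zero on $J$. Also $R_k^{-2}\int_J|\dot x|^2=2R_k^{-2}\int_J(h+U_K)$ would tend to zero. Thus $M_k+\|x\|_{H^1(J)}^2=o(R_k^2)$, contrary to the definition of $R_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:action}]
For the whole system, condition \eqref{eq:detached} is empty. By Lemma \ref{lem:induction} its measure vanishes on $[0,1]$, whereas it has mass one.
\end{proof}

\section{The Morse index and the total rotation}\label{sec:rotation}

This section proves \eqref{eq:I2}. We first follow a single isolated cluster through the three ranges of its normalised energy $H$, and then argue by induction.

\begin{thm}\label{thm:rotation}
Every solution satisfies $\Theta(q;J)\le C\bigl(1+\iota(q;J)\bigr)$ on every interval $J$.
\end{thm}

We say that a path satisfies the \emph{\MC-condition} if it is stationary and \eqref{eq:M} holds on all subintervals. By Lemma \ref{lem:cut} and Theorem \ref{thm:action}, it suffices to prove the following statement. In the definition of $\Theta$, the integral for a pair is now taken over the times at which $q_i\ne q_j$.

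\begin{prop}\label{prop:rotation}
Let $q$ satisfy the \MC-condition on a compact interval $J$. Then $\Theta(q;J)$, the number of collision times, and the length of the curve $q/|q|$ are all at most $C$.
\end{prop}

In the rest of the section $q$ satisfies the \MC-condition. This condition is invariant under rescaling and time reversal.

\subsection{The motion of an isolated cluster}

\begin{defn}
A cluster $K$ is \emph{isolated} on a compact interval $J$ if there is a positive \emph{affine} function $D$ on $J$ such that
\[
r\le\eps D,\qquad |q_l-q_i|\ge D\quad\text{for }i\in K,\ l\notin K .
\]
A subinterval is \emph{good} if $r>0$ in its interior, $\int|\dot s|\,dt\le C$ on it, and one of the following holds on it:
\begin{enumerate}
\item[(a)] $C^{-1}\ell\le r\le C\ell$ for some positive affine function $\ell$;
\item[(b)] $W(s)\le C$.
\end{enumerate}
\end{defn}

The whole system is always isolated, with $D$ a large constant. For an isolated cluster, \eqref{eq:tidal} gives
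\begin{equation}\label{eq:f}
|F|\le CrD^{-\alpha-2},\qquad |f|\le C(r/D)^{\alpha+2}\le C\eps^{\alpha+2}.
\end{equation}
We fix $\eps\in(0,1)$ so small that $|f|\le\eta$ and that the two smallness requirements in Lemmas \ref{lem:neg} and \ref{lem:pos} are met. The constants in those requirements do not depend on $\eps$.

In the next three lemmas, $K$ has at least two bodies and is isolated on $J=[0,T]$.

\begin{lem}\label{lem:neg}
Suppose that $D$ is non-decreasing and $H(0)\le-\eta$. Then $T\le C|h(0)|^{-1/(1-\gamma)}$. Moreover, $J$ can be divided into at most $C$ intervals, each of which either is good or satisfies $H\ge-\eta$.
\end{lem}

\begin{proof}
Rescale so that $h(0)=-1$. Then $r(0)\ge\eta^{1/\alpha}$, and $D\ge r(0)/\eps$ on $J$. Let $[0,T_1]$ be the maximal interval on which $|h+1|\le\frac12$. There $U_K\ge\frac12$, so \eqref{eq:M} gives $T_1\le C$ and $\int|\dot x|^2\le2\int U_K\le C$. Hence $r\le Cr(0)$, and by \eqref{eq:f}
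\[
|h+1|\le\int_0^{T_1}|\dot x||F|\,dt\le C\eps^{\alpha+2}<\tfrac12 .
\]
So $T_1=T$.

We have $H\ge-\eta$ wherever $r\le r_*:=(2\eta/3)^{1/\alpha}$. Since $T\le C$ and $\int\dot r^2\le C$, we can divide $J$ into at most $C$ intervals on which $r$ oscillates by at most $r_*/2$. On each of them either $r\le r_*$ or $r\ge r_*/2$. In the second case the interval is good of type (a), because $|\dot s|\le|\dot x|/r$.
\end{proof}

\begin{lem}\label{lem:pos}
Suppose that $r$ is non-decreasing on $J$ and $H(0)\ge\eta$. Then $J$ is good, and the total variation of $h$ on $J$ is less than $h(0)/2$.
\end{lem}

\begin{proof}
Rescale so that $h(0)=1$. Then $r_0:=r(0)\ge\eta^{1/\alpha}$. Put $\ell(t)=r_0+t$ and $\ell_j=2^jr_0$, and let $J_j$ be the part of $J$ where $\ell_j\le\ell\le\ell_{j+1}$.

As long as $|h-1|\le\frac12$, \eqref{eq:convex} gives $r^2\ge r_0^2+t^2$, and \eqref{eq:M} gives $\int_0^t|\dot x|^2\le3t+2\Lambda t^\gamma\le C\ell(t)$. Therefore
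\[
\int_0^t|\dot x|\le C\ell(t),\qquad C^{-1}\ell\le r\le C\ell,\qquad
\int_0^t|\dot h|\le C\eps^{\alpha+2}\sum_j\ell_j^{-\alpha}<\tfrac12 .
\]
So these estimates hold on all of $J$.

It remains to bound the length of $s$. Consider the absolutely continuous function
\[
S=r^2(2h-\dot r^2)=r^4|\dot s|^2-2r^2U_K(x).
\]
By \eqref{eq:virial} and $\dot r\ge0$,
\[
\dot S=2r^2\ip{\dot x}F-2r\dot r\bigl((2-\alpha)U_K(x)+\ip xF\bigr)\le Cr^{1-\alpha}|\dot x| .
\]
Summing over the intervals $J_j$ gives $S\le2r_0^2+C\ell^{2-\alpha}$. Thus $r^2|\dot s|^2\le C(r_0/\ell)^2+C\ell^{-\alpha}+2U_K(x)$. The Cauchy--Schwarz inequality and \eqref{eq:M} now yield
\[
\int_{J_j}|\dot s|\,dt\le C\bigl(2^{-j}+\ell_j^{-\alpha/2}+\ell_j^{(\gamma-1)/2}\bigr),
\]
and the sum over $j$ is at most $C$.
\end{proof}

The remaining range is a neighbourhood of the collision manifold, where the motion can stay for an arbitrarily long $\tau$-time. We shall use the gradient inequality of \L ojasiewicz \cite{Loj63}. By compactness, its local form implies the following global one. If $W$ is real analytic near a compact set $\mathcal K$, then there are a non-empty finite set $\Sigma\subset\R$, an exponent $\theta\in[\frac12,1)$ and a constant $C$ such that
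\begin{equation}\label{eq:loj}
\dist(W(s),\Sigma)^\theta\le C|\nabla W(s)|\qquad\text{for }s\in\mathcal K .
\end{equation}
No finiteness or non-degeneracy of the central configurations is required.

\begin{lem}\label{lem:par}
Suppose that $r$ is increasing and $|H|\le\eta$ on $J$; we allow $r(0)=0$. Then $J$ can be divided into at most $C$ good intervals.
\end{lem}

\begin{proof}
\emph{Step 1: intervals of bounded $\tau$-length.} We have $|\dot x|^2\le3U_K(x)$ on $J$. Consider a subinterval of $\tau$-length $\tau_0$, on which $r$ grows from $r_1$ to $r_2$. Its duration $\Delta$ is at most $\tau_0r_2^{1/\beta}$. By \eqref{eq:M},
\[
r_2-r_1\le\Bigl(\Delta\int|\dot x|^2\Bigr)^{1/2}\le C\Delta^\beta\le C\tau_0^\beta r_2 .
\]
So $r_2\le2r_1$ if $\tau_0$ is a small constant. Also $(v^2+|s'|^2)\,d\tau=r^{-\gamma/\beta}|\dot x|^2dt$. Using \eqref{eq:M} again and \eqref{eq:energy}, we find that on every subinterval of $\tau$-length at most two,
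\begin{equation}\label{eq:unit}
r_2\le Cr_1,\qquad\int\bigl(v^2+|s'|^2+W(s)\bigr)\,d\tau\le C .
\end{equation}
Such intervals are good of type (a), so we may assume that $J$ is longer.

By \eqref{eq:unit} and \eqref{eq:v}, $v\le C$ on $J$. Remove from $J$ an initial piece of $\tau$-length one, and call the rest $J'$. If $r(0)=0$, then $\tau\to-\infty$ as $t\to0$ and we remove nothing. Since $v\ge0$, \eqref{eq:convex} gives $v\ge c$ on $J'$. Integrating $dt=r^{1/\beta}d\tau$, we conclude that
\begin{equation}\label{eq:vbounds}
c\le v\le C,\qquad c\,t\le r^{1/\beta}\le C\,t\qquad\text{on }J' .
\end{equation}

\emph{Step 2: the perturbation decays exponentially.} Let $\tau_e$ correspond to $t=T$. We claim that $r/D\le Ce^{-c|\tau-\tau_*|}$ on $J'$ for some $\tau_*$. If $D$ is non-increasing, this holds with $\tau_*=\tau_e$. Otherwise $D=D_0+D_1t$ with $D_0,D_1>0$, and by \eqref{eq:vbounds} the ratio $D/r$ is comparable to $D_0r^{-1}+D_1r^{\alpha/2}$. This sum grows exponentially in $\tau$ away from the point $\tau_*$ at which it is least on $J'$, and $D/r\ge1$ at that point. The claim follows.

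By \eqref{eq:f}, $f$ obeys the same kind of bound. Integrating $h'$ backwards from $\tau_e$ gives
\begin{equation}\label{eq:H}
|H(\tau)|\le\eta\,e^{-c(\tau_e-\tau)}+C\int_\tau^{\tau_e}e^{-c(\tilde\tau-\tau)}\,|f|\,(1+|s'|)\,d\tilde\tau .
\end{equation}
In view of \eqref{eq:unit}, and with a smaller $c$,
\[
|H|+|f|\le C(w_1+w_2),\qquad w_1=e^{-c|\tau-\tau_*|},\quad w_2=e^{-c(\tau_e-\tau)} .
\]
Integrating the first equation in \eqref{eq:v}, we obtain
\begin{equation}\label{eq:L2}
\int_{J'}|s'|^2d\tau\le C .
\end{equation}

\emph{Step 3: quiet intervals.} Starting from $\tau_e$, cut $J'$ into intervals of $\tau$-length one, with at most one shorter remainder. Call a unit interval \emph{quiet} if $\int|s'|^2d\tau\le\delta$ on it. By \eqref{eq:unit}, a quiet interval contains a time at which $W(s)\le C$, and $s$ moves by at most $\sqrt\delta$ on it. So we can fix $\delta$ such that $W(s)\le C$ throughout every quiet interval, with a larger $C$.

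By \eqref{eq:L2}, at most $C$ intervals are not quiet, and these are good by Step 1. The quiet intervals form at most $C$ blocks of consecutive intervals. We also cut these blocks at $\tau_*$. It remains to bound the length of $s$ on a block.

\emph{Step 4: the length of a block.} On a block, $s$ lies in the compact collision-free set $\mathcal K=\{W\le C\}$. Equation \eqref{eq:s} holds, and $s'$ is bounded by \eqref{eq:energy}. Following \cite{HJ98,CJ03}, put
\[
E=W(s)-\tfrac12|s'|^2+b_1\ip{\nabla W(s)}{s'}+b_2(\pm w_1^2+w_2^2),\qquad z=|s'|+|\nabla W(s)|+w_1+w_2,
\]
where the sign is chosen so that $\pm w_1^2$ is increasing. By \eqref{eq:s} and \eqref{eq:vbounds},
\begin{align*}
\bigl(W(s)-\tfrac12|s'|^2\bigr)'&=\bigl(1-\tfrac\alpha2\bigr)v|s'|^2-\ip f{s'}\ge c|s'|^2-C|f|^2,\\
\ip{\nabla W(s)}{s'}'&\ge\tfrac12|\nabla W(s)|^2-C|s'|^2-C|f|^2 .
\end{align*}
Choosing $b_1>0$ small and then $b_2$ large, we get $E'\ge cz^2$.

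The functions $E$ and $z$ are bounded, and $|E-W(s)|\le Cz^2$. As $\theta\ge\frac12$, \eqref{eq:loj} gives $\dist(E,\Sigma)^\theta\le Cz$. Hence
\[
\int|s'|\,d\tau\le\int z\,d\tau\le C\int\frac{E'\,d\tau}{\dist(E,\Sigma)^\theta}\le C\int_{-C}^{C}\frac{dy}{\dist(y,\Sigma)^\theta}\le C .
\]
So each block is good of type (b).
\end{proof}

\begin{cor}\label{cor:good}
If $K$ is isolated on $J$, then $J$ can be divided into at most $C$ good intervals.
\end{cor}

\begin{proof}
Reversing time if necessary, assume that $D$ is non-decreasing. If $H\le-\eta$ somewhere, apply Lemma \ref{lem:neg} from the first such time onwards. This leaves at most $C$ intervals on which $H\ge-\eta$.

On each of them $r^2$ is strictly convex by \eqref{eq:convex}. After cutting at its minimum and possibly reversing time, we may assume that $r$ is increasing. Apply Lemma \ref{lem:par} up to the first time at which $H\ge\eta$, and Lemma \ref{lem:pos} afterwards. These two lemmas allow $D$ to have either slope.
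\end{proof}

\subsection{From one cluster to the whole system}

\begin{proof}[Proof of Proposition \ref{prop:rotation}]
The length of $q/|q|$ is bounded by Corollary \ref{cor:good}, applied to the whole system. We prove the following by induction on the number of bodies in $K$: if $K$ is isolated on $J$, then the total rotation of the pairs in $K$ and the number of their collision times are at most $C$. This is trivial for one body. By Corollary \ref{cor:good}, we may assume that $J$ is good.

The direction of $q_i-q_j$ is that of $s_i-s_j$. Wherever $|s_i-s_j|\ge c$, it moves with speed at most $C|\dot s|$. This settles case (b), in which there is no collision in the interior of $J$.

Consider case (a), with $C_1^{-1}\ell\le r\le C_1\ell$. A point $\bar s\in\E_K$ divides $K$ into proper subclusters according to the coincidences among the $\bar s_i$. Choose $\delta\in(0,1)$ and a neighbourhood of $\bar s$ on which bodies of different subclusters are at distance at least $\delta$, while each subcluster has size at most $\eps\delta/C_1^2$. Finitely many of these neighbourhoods cover $\E_K$, and the cover has a Lebesgue number. Since $s$ has length at most $C$, we can divide $J$ into at most $C$ intervals, on each of which $s$ stays in one neighbourhood.

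On such an interval, pairs from different subclusters do not collide and have total rotation at most $C$. Each subcluster is isolated there, with the affine function $\delta\ell/C_1$. Indeed, its size is at most $\eps\delta\ell/C_1$, the other bodies of $K$ are at distance at least $\delta r\ge\delta\ell/C_1$, and the bodies outside $K$ are at distance at least $r/\eps$. The induction hypothesis applies to the subclusters. This proves the proposition, and with it Theorem \ref{thm:rotation}.
\end{proof}

\section{Motions of finite index}\label{sec:class}

We now show that the asymptotic motions exhaust the solutions of finite index. Once this is known, the spectral criterion follows from Hardy's inequality, as in \cite{BS08,BHPT,HOY21}.

\begin{thm}\label{thm:class}
Let $q$ be a solution with maximal forward interval $[0,T)$. If $\iota(q;[0,T))<\infty$, then $q$ is an asymptotic motion, and each of its limit shapes satisfies \eqref{eq:BS} with $\ge$ in place of $>$. Conversely, an asymptotic motion whose limit shapes all satisfy the \BS-condition has finite index.
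\end{thm}

\begin{proof}
Suppose that the index is finite. Then $q$ is stable on some $[t_0,T)$, since otherwise there would be infinitely many negative variations with disjoint supports. So the \MC-condition holds on $[t_0,T)$. We apply the estimates of Section \ref{sec:rotation} on its compact subintervals; their constants do not depend on the subinterval.

\emph{Step 1: parabolic ends.} Let $K$ be a cluster that is isolated on all compact intervals close to $T$. Suppose that $|H|\le\eta$ near $T$, that $f\to0$, and that $r$ tends monotonically to $0$ or to $\infty$. In the first case suppose also that $h$ is bounded. Then $H\to0$; in the second case this follows from \eqref{eq:H} by letting $\tau_e\to\infty$.

By Lemma \ref{lem:par}, $s$ has finite length and so converges to some $s_K$. The $\tau$-length is infinite by \eqref{eq:vbounds}, and by \eqref{eq:L2} all unit intervals near the end are quiet. Hence $W(s)$ and $s''$ are bounded, and $s'\to0$. Integrating \eqref{eq:s} over unit intervals gives $\nabla W(s_K)=0$, and \eqref{eq:energy} gives $v^2\to2W(s_K)$. Let $\bar t$ denote $T-t$ if $T<\infty$ and $t$ if $T=\infty$. Since $\frac d{dt}r^{1/\beta}=v/\beta$,
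\begin{equation}\label{eq:limit}
\frac{x_K(t)}{\bar t^{\,\beta}}\to\Bigl(\frac{\sqrt{2W(s_K)}}\beta\Bigr)^{\beta}s_K .
\end{equation}

\emph{Step 2: $T<\infty$.} By \eqref{eq:M} and conservation of energy, $\dot q\in L^2$ near $T$. So $q(t)$ has a limit. A maximal colliding cluster is isolated near $T$, with constant $D$, and its energy is bounded by \eqref{eq:virial}. Hence $H\to0$, and $r^2$ is convex and decreases to zero. Step 1 applies.

\emph{Step 3: $T=\infty$.} Let $K$ be the whole system, or a cluster with $r=o(t)$ whose distance from the other bodies grows at least linearly. For large times $K$ is isolated with non-decreasing $D$, and $f\to0$. The bound on the duration in Lemma \ref{lem:neg} shows that $H>-\eta$ for all large times. By \eqref{eq:convex}, $\frac{d^2}{dt^2}r^2\ge cr^{-\alpha}$, so $r$ eventually increases to infinity.

If $H<\eta$ from then on, Step 1 applies. Otherwise Lemma \ref{lem:pos} shows that $s$ converges and that $h\to h_\infty>0$. Since $\int_{t_0}^tU=o(t)$, \eqref{eq:virial} gives $r^2/t^2\to2h_\infty$, and $x_K/t$ has a non-zero limit.

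Applied to the whole system, this shows that $q(t)/t$ converges. Each final cluster is then of the kind just considered and has $r=o(t)$, so it satisfies \eqref{eq:limit}. Thus $q$ is an asymptotic motion.

\emph{Step 4: the spectral condition.} Let $q$ be any asymptotic motion. Newton's equations force the limit in Definition \ref{def:as} to have the size given in \eqref{eq:limit}. Since $\beta(\alpha+2)=2$, the matrix $\bar t^{\,2}D^2U(q(t))$ converges to
\[
B=\bigoplus_K\frac{\beta^2}{2U_K(s_K)}\,D^2U_K(s_K)\ \oplus\ 0,
\]
where the sum is over the final clusters. The eigenvalue of $D^2U_K(s_K)$ in the direction $s_K$ is positive. The other eigenvalues are $\mu-\alpha U_K(s_K)$, where $\mu$ runs over the eigenvalues of $D^2(U_K|_{\E_K})(s_K)$. Hence $B>-\frac14$ is equivalent to \eqref{eq:BS} for all $K$, and likewise for the weak inequalities.

If $B>-\frac14$, Hardy's inequality shows that $q$ is stable on some $[t_1,T)$. Then $\iota(q;[0,T))\le\iota(q;[0,t_1])+\dim\X<\infty$. If $B$ has an eigenvalue $\nu<-\frac14$, there is $\varphi\in C_c^\infty(0,\infty)$ with $\int\dot\varphi^2+\nu\varphi^2/t^2<0$. Dilates of $\varphi$, multiplied by an eigenvector, give infinitely many negative variations with disjoint supports.
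\end{proof}

\section{Braids and the action spectrum}\label{sec:spectrum}

In this section $d=2$, and we identify the plane with $\C$. We use two measures of the complexity of a free homotopy class $\sigma$.

The \emph{crossing number} $|\sigma|$ is the minimum, over the loops in $\sigma$, of the number of triples $(t,i,j)$ with $i<j$ and $\re q_i(t)=\re q_j(t)$. It is the least number of crossings in a diagram of the braid.

The \emph{splitting number} is the least $k$ such that some loop in $\sigma$ can be cut into $k$ arcs with the following property: along each arc, the bodies form two fixed non-empty groups separated by a moving line of fixed direction.

\begin{thm}\label{thm:spectrum}
Let $n\ge2$, $\alpha\in(0,2)$ and the masses be arbitrary.
\begin{enumerate}
\item[(i)] If $\sigma$ contains a periodic solution of Morse index $k$, then $|\sigma|\le C(1+k)$. In particular, only finitely many classes contain a collision-free local minimiser of the action.
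\item[(ii)] The function $\sigma\mapsto A(\sigma)$ takes only finitely many values. Moreover, $A(\sigma)$ is also the infimum of the action over $\overline\sigma$.
\item[(iii)] If the splitting number of $\sigma$ exceeds a constant $C$, then the minimisers of $\sigma$ are exactly the homothetic loops with one total collision per period whose shape minimises $U$ on the inertia ellipsoid.
\end{enumerate}
\end{thm}

For the proof, divide $\C$ into five convex cones: the open right and left half-planes, the two open halves of the imaginary axis, and $\{0\}$. The \emph{sign} of a complex number is the cone that contains it. A time is \emph{special} for a loop if $\re q_i=\re q_j$ for some pair; collision times are special. If there are finitely many special times, the \emph{diagram} of the loop is the cyclic list of the signs of all $q_i-q_j$, at the special times and on the intervals between them.

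There are finitely many diagrams with a given number of special times. Collision-free loops with the same diagram are linearly homotopic after a reparametrisation. So only finitely many classes have a given crossing number. The corresponding facts for loops with collisions are in Appendix \ref{app}.

\begin{lem}\label{lem:crofton}
Every $H^1$ loop can be rotated so that there are at most $\Theta(q;[0,1])/\pi$ triples $(t,i,j)$ with $i<j$, $\re q_i(t)=\re q_j(t)$ and $q_i(t)\ne q_j(t)$.
\end{lem}

\begin{proof}
By the area formula, the integral over $\phi\in[0,\pi]$ of the number of such triples for $e^{\mathrm i\phi}q$ is the sum of the total variations of the arguments of the $q_i-q_j$. This sum is $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
(i) The index $\iota(q;[0,1])$ is at most the Morse index of $q$ in the loop space. Rotations preserve the class. So the claim follows from Theorem \ref{thm:rotation} and Lemma \ref{lem:crofton}.

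(ii) Let $\overline A(\sigma)\le A(\sigma)$ be the infimum over $\overline\sigma$. We argue by induction on the number of bodies, both infima being zero for one body. Take a minimising sequence in $\overline\sigma$. Each body stays within a bounded distance of its initial position.

Suppose first that the sequence is unbounded. Along a subsequence, the bodies form two fixed groups whose projections on a fixed line are separated by a gap tending to infinity. Let $\sigma_1,\sigma_2$ be the classes obtained from $\sigma$ by keeping only one group. Dropping the interaction between the groups gives $\overline A(\sigma)\ge\overline A(\sigma_1)+\overline A(\sigma_2)$. On the other hand, $\sigma$ contains a loop whose two groups are separated by a fixed line. After pulling the groups far apart, we can deform them independently into arbitrary loops of $\sigma_1$ and $\sigma_2$. Hence $A(\sigma)\le A(\sigma_1)+A(\sigma_2)$. By induction,
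\[
\overline A(\sigma)=A(\sigma)=A(\sigma_1)+A(\sigma_2),
\]
and this number lies in a finite set.

Suppose now that the sequence is bounded. By lower semicontinuity, $\sigma$ has a minimiser $q$. It satisfies the \MC-condition by Theorem \ref{thm:action}. By Proposition \ref{prop:rotation} and Lemma \ref{lem:crofton}, after a rotation it has at most $C$ special times. So its diagram belongs to a fixed finite set, and Lemma \ref{lem:nogap} gives $A(\sigma)=\A(q)=\overline A(\sigma)$.

If a minimiser $p$ of another class $\sigma'$ has the same diagram as $q$, then Lemma \ref{lem:diagram} gives $p\in\overline\sigma$ and $q\in\overline{\sigma'}$. Hence $A(\sigma)=A(\sigma')$. The diagram therefore determines the value, and (ii) follows.

(iii) If the splitting number is greater than one, the first case above does not occur, so minimisers exist. Let $q$ be a minimiser without total collision. Each point of the inertia ellipsoid has a neighbourhood on which a line of fixed direction separates two fixed groups. The curve $q/|q|$ has length at most $C$ by Proposition \ref{prop:rotation}. So $q$ can be cut into at most $C$ arcs, each lying in one of these neighbourhoods. The same holds for the loops of $\sigma$ close to $q$, and the splitting number is at most $C$.

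For larger splitting numbers, then, every minimiser has a total collision, say at $t=0$. Let $u_0$ be the minimum of $U$ on the ellipsoid. Then
\[
\A(q)\ge\int_0^1\tfrac12\dot r^2+u_0r^{-\alpha}\,dt,\qquad r(0)=r(1)=0 .
\]
The right-hand side is strictly convex in $r$. Its unique minimiser is the one-dimensional ejection--collision motion of duration one. The loop $q$ attains this value exactly when it has this size and a constant shape $s$ with $U(s)=u_0$. These homothetic loops belong to $\overline\sigma$ for every $\sigma$, because an arbitrarily small copy of any braid can be inserted at the collision. This proves (iii).
\end{proof}

\begin{rem}
For $n\ge3$, statement (iii) applies to all high powers of any pseudo-Anosov pure braid. Along each arc of a splitting, a convex curve around one of the two groups is carried with the bodies, and this curve can be chosen essential. Two consecutive curves have bounded intersection number. Hence the translation length of the braid on the curve graph (the Farey graph if $n=3$) is at most a constant times the splitting number. By \cite{MM99}, this translation length grows linearly along the powers of a pseudo-Anosov class.
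\end{rem}

\begin{rem}
Statement (i) also applies under symmetry constraints. For example, a collision-free local minimiser among the choreographies of $n$ equal masses \cite{CGMS02} is stable on every interval of length $1/n$. By Theorem \ref{thm:rotation}, such choreographies have only finitely many braid types for each $n$.
\end{rem}

\appendix
\section{Loops with finitely many collisions}\label{app}

Let $q\in\overline\sigma$ have finitely many collision times $t_1,\dots,t_m$. Near $t_k$ we write $q=\bar q+x$, where $\bar q$ is obtained by moving each body to the barycentre of its maximal colliding cluster. By \emph{windows} we mean the intervals $[t_k-\delta,t_k+\delta]$, with $\delta$ small.

Outside the interiors of the windows, $q$ stays away from collisions. Interpolating linearly near their endpoints, we therefore find loops $\tilde q\in\sigma$ that are arbitrarily close to $q$ and equal to $q$ outside the windows.

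\begin{lem}\label{lem:diagram}
Let $q$ and $p$ be $H^1$ loops with finitely many special times and the same diagram. If $q\in\overline\sigma$, then $p\in\overline\sigma$.
\end{lem}

\begin{proof}
Write $q_{ij}=q_i-q_j$. After a piecewise linear reparametrisation, $q_{ij}(t)$ and $p_{ij}(t)$ have the same sign for all $t$. Choose $\tilde q$ as above. Let $\hat p$ be obtained from $p$ by multiplying the internal configuration of each colliding cluster by a cut-off $\chi\in[0,1]$. We take $\chi=0$ on the windows and $\chi=1$ outside the doubled windows.

We claim that $\tilde q+L\hat p$ is collision-free for all $L\ge0$. There are three cases.
\begin{itemize}
\item Outside the doubled windows, $\tilde q_{ij}$ and $\hat p_{ij}$ have the same non-zero sign.
\item In the doubled window around $t_k$, suppose that $i$ and $j$ collide at $t_k$. Then $\tilde q_{ij}\ne0$, and $\hat p_{ij}=\chi p_{ij}$ either vanishes or has the sign of $\tilde q_{ij}$.
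\item In the same window, suppose that they do not collide. Then $\tilde q_{ij}$ and $\hat p_{ij}$ are close to $q_{ij}(t_k)$ and $p_{ij}(t_k)$, which are non-zero and do not point in opposite directions.
\end{itemize}
Hence $\hat p+\tilde q/L\in\sigma$. Let $L\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{lem}\label{lem:nogap}
If $q\in\overline\sigma$ has finitely many collision times, then $A(\sigma)\le\A(q)$.
\end{lem}

\begin{proof}
We may assume that $\A(q)<\infty$. Since $q\in H^1$, we have $|x(t_k\pm\delta)|^2=o(\delta)$. Since $U(q)$ is integrable, there is a sequence $\delta\to0$ along which $\delta\,U(q(t_k\pm\delta))\to0$ for all $k$ and both signs. For such $\delta$ choose $\tilde q$ as above, and let $\tilde x$ be its internal part. Replace its arc in each window by the following four moves, where $\rho>0$ is small.
\begin{enumerate}
\item Keeping $\bar q$ fixed, contract $x(t_k-\delta)$ by the factor $\rho$, following the profile $(t/\delta)^\beta$ backwards.
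\item Keeping $\bar q$ fixed, run through the path $\rho\tilde x$ in time $\rho^{1/\beta}$.
\item Expand to $x(t_k+\delta)$, following the profile $(t/\delta)^\beta$.
\item Keeping $x$ fixed, move $\bar q$ along its original path in time $2\delta$.
\end{enumerate}
The clusters remain small and far apart, so the new loop is collision-free and homotopic to $\tilde q$.

Moves (1) and (3) have action $O\bigl(|x(t_k\pm\delta)|^2/\delta+\delta\,U(q(t_k\pm\delta))+\delta\bigr)$, which tends to zero with $\delta$. The same is true of move (4). For fixed $\delta$ and $\tilde q$, move (2) has action $O(\rho^\gamma)$. The period of the new loop is $1+O(\delta+\rho^{1/\beta})$, and we restore it to one by a linear change of time. Let $\rho\to0$ and then $\delta\to0$.
\end{proof}

\end{document}
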